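\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\irm}{\mathrm i}
\newcommand{\Lloc}{L^1_{\mathrm{loc}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Wr}{Wr}

\title{Rationality or a natural boundary:\\ a dichotomy for degree sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

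\begin{abstract}
We prove that the generating series of the degree sequence of a dominant polynomial map, in any dimension and any characteristic, is either rational or has a natural boundary. The same holds for endomorphisms of open subsets of smooth projective varieties, for pseudo-regularizable birational maps in characteristic zero, and for monomial maps in every codimension. These results follow from an extension of Szeg\H{o}'s theorem to all piecewise linear recurrences. We also show that the series of a polynomial map can be differentially algebraic without being rational, and that the dichotomy fails in codimension two.
\end{abstract}

\section{Introduction}

Let $f\colon X\dashrightarrow X$ be a dominant rational self-map of a normal projective variety of dimension $d$ over an algebraically closed field, and let $D$ be a Cartier divisor, usually ample. For $0\le k\le d$ we put
\[
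\deg_{D,k}(f^n)=((f^n)^*D^k\cdot D^{d-k}),\qquad
\Delta_{k,f,D}(z)=\sum_{n\ge0}\deg_{D,k}(f^n)z^n\in\Z[[z]].
\]
For a polynomial map of $\mathbb A^d$ we take $X=\mathbb P^d$ and $D=\mathcal O(1)$, and drop $D$ from the notation. Degrees grow at most exponentially~\cite{Dang}, so these series converge near $0$. For $D$ ample, Hu~\cite{Hu} recently determined their growth up to a polynomial factor. When the dynamical degrees satisfy $\lambda_k^2>\lambda_{k-1}\lambda_{k+1}$, he also continued $\Delta_{k,f,D}$ meromorphically past its first pole. We ask what eventually stops such a continuation.

Sometimes nothing does. The series $\Delta_{1,f,D}$ is rational for algebraically stable maps, for birational surface maps~\cite{DF}, and for polynomial maps of $\C^2$~\cite{FJ}. It can be irrational for monomial maps~\cite{HP,BK}. Nguyen~\cite{Nguyen} proposed to locate degree series in the chain
\[
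\mathrm{Rat}\subset\mathrm{Alg}\subset\mathrm{Hol}\subset\mathrm{DiA}
\]
of rational, algebraic, holonomic and differentially algebraic series. He found a natural boundary for monomial maps under a condition on the eigenvalues. He also proved that the series of a monomial surface map is either rational or has a natural boundary, and asked whether this persists in higher dimension~\cite[Remark~1.1]{Nguyen}. His proof starts from a closed formula for the degrees. We establish the dichotomy for a much larger class of maps, for which no such formula is available.

We say that a power series \emph{has a natural boundary} if it extends meromorphically, with finitely many poles, to a disk $\D(0,R)$ with $0<R<\infty$, and extends across no arc of the boundary circle. Such a series is not holonomic, since holonomic functions continue along all paths that avoid a finite set. A prime divisor of $X$ is \emph{destabilizing} if some iterate of $f$ sends its generic point into the indeterminacy locus $I(f)$. On a smooth variety, the absence of such divisors implies algebraic stability, and hence rationality.

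\begin{maintheorem}\label{A}
Let $f$ be a dominant rational self-map of a smooth projective variety $X$. Assume that $f$ has only finitely many destabilizing prime divisors. Then, for every divisor $D$, the series $\Delta_{1,f,D}$ is either rational or has a natural boundary. In particular, it is rational as soon as it is algebraic or holonomic.
\end{maintheorem}

A birational map is \emph{pseudo-regularizable} if it is birationally conjugate to a self-map of a smooth, not necessarily complete, variety that is an isomorphism in codimension one; see~\cite{Kuz}.

\begin{maincorollary}\label{B}
The series $\Delta_{1,f,D}$ is either rational or has a natural boundary in each of the following cases.
\begin{enumerate}
\item The map $f$ is a dominant polynomial map of $\mathbb A^d$. More generally, $X$ is smooth and $f$ restricts to an endomorphism of a dense open subset.
\item The characteristic is zero, and $f$ is a pseudo-regularizable birational self-map of a normal projective variety.
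\end{enumerate}
\end{maincorollary}

Theorem~\ref{A} rests on a result about power series. We call a complex sequence $(a_n)_{n\ge0}$ \emph{piecewise recurrent} if there is an integer $s$ with the following property: for every $N$, the windows $(a_n,\dots,a_{n+N})$, $n\ge0$, lie in a finite union of linear subspaces of $\C^{N+1}$ of dimension at most $s$. We then say that it has \emph{rank at most $s$}. The basic example is a sequence with
\[
a_{n+s}=L_n(a_n,\dots,a_{n+s-1}),
\]
where the linear forms $L_n$ are taken from a finite set in a completely arbitrary order.

\begin{maintheorem}\label{C}
Let $(a_n)$ be piecewise recurrent, and assume that $A(z)=\sum a_nz^n$ converges near $0$. Then either $A$ is the sum of a rational function and an entire function, or $A$ has a natural boundary. If the $a_n$ are integers, then $A$ is rational in the first case.
\end{maintheorem}

The hypothesis covers Szeg\H{o}'s series with finitely many distinct coefficients, Hecke's series $\sum\{n\theta\}z^n$, and Fabry's series whose gaps tend to infinity; see~\cite{Bieb,BS} for these classical results. It covers sequences chosen termwise among finitely many linear recurrences, which Coons~\cite{Coons} treated when the characteristic roots have arguments in $\pi\mathbb Q$. It also covers the coordinates of every orbit of every piecewise affine map with finitely many pieces. Here are two more applications. The first answers Nguyen's question in its original setting.

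\begin{maincorollary}\label{D}
Each of the following series is either rational or has a natural boundary.
\begin{enumerate}
\item The series $\Delta_{k,f,D}$, for a dominant monomial self-map $f$ of a projective toric variety, an ample $D$, and any $k$.
\item The series $\sum_n\ord_E((f^n)^*Z)z^n$, for an arbitrary dominant rational self-map $f$ of $X$, a prime divisor $E$, and a Cartier divisor $Z$.
\end{enumerate}
\end{maincorollary}

Finally, two natural strengthenings of Theorem~\ref{A} are false.

\begin{maintheorem}\label{E}
Let the base field be $\C$.
\begin{enumerate}
\item There is a dominant polynomial map $f$ of $\mathbb A^8$ such that $\Delta_{1,f}$ is differentially algebraic and not rational.
\item For $f(x,y,w)=(x,\;x(y^2-1),\;x(y-1)^2w)$ we have
\[
\Delta_{2,f}(z)=\frac1{1-z}+\frac{2z}{(1-2z)^2}
+\frac{z}{1-2z}\Big(1+\frac1{\sqrt{1-4z^2}}\Big),
\]
which is algebraic and not rational.
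\end{enumerate}
\end{maintheorem}

Thus, among first degree series of polynomial maps, the chain above becomes $\mathrm{Rat}=\mathrm{Alg}=\mathrm{Hol}\subsetneq\mathrm{DiA}$.

\begin{remark}
We do not know whether the finiteness assumption in Theorem~\ref{A} can be removed. The maps of Bell, Diller and Jonsson~\cite{BDJ} satisfy its conclusion, by~\cite[Corollary~B]{Nguyen}. Our method does not decide which alternative holds for a given map, and it does not compute $R$.
\end{remark}

Let us outline the proof of Theorem~\ref{C}. The P\'olya--Carlson theorem does not apply, since degree series can have $R<1$. If $A$ continues across an arc, its coefficients are interpolated by an entire function with fewer than one zero per unit length in suitable regions. Limits of its translates define a stationary random entire function. By comparing two very close translates, we construct larger and larger stationary spaces of entire functions whose integer windows still lie in the given subspaces. Each step raises the density of zeros of the Wronskian by less than one. Carlson's uniqueness theorem then bounds the dimension of these spaces by $s$. The construction must therefore stop, and this forces a linear recurrence.

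Several ingredients have precedents. Counting zeros of an interpolating function is the classical route to Fabry's theorem~\cite{Bieb}. Limits of translates of coefficient sequences were used by Agmon~\cite{Agmon} and by Breuer and Simon~\cite{BS}. For finitely valued stationary processes with a spectral gap, see~\cite{BSW}. The rescalings below come from Azarin's theory~\cite{Azarin}. Extracting a new direction from two nearby orbits is in the spirit of the drift arguments of homogeneous dynamics.

Section~\ref{val} relates degrees to piecewise recurrent sequences, and Section~\ref{aux} contains the analytic lemmas. Theorem~\ref{C} and its consequences are proved in Section~\ref{proof}, and Theorem~\ref{E} in Section~\ref{ex}.

\subsection*{Notations}
In Sections~\ref{aux} and~\ref{proof} we write $z=x+\irm y$. Zeros are counted with multiplicity, and intervals have positive length. The Riesz measure $\mu_h$ of a subharmonic function $h$ is normalized so that $\mu_{\log|z|}$ is the unit mass at $0$. A polynomial $P=\sum p_it^i$ acts on sequences and functions by $(Pa)_n=\sum p_ia_{n+i}$ and $(P\phi)(z)=\sum p_i\phi(z+i)$.

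\section{Valuations and degree sequences}\label{val}

Piecewise recurrent sequences form a vector space. It is stable under shifts, under complex conjugation, and under $a_n\mapsto c^na_n$.

\subsection{Orbits of valuations}

Let $K$ be the function field of $X$. For a prime divisor $E\subset X$, define valuations of $K$ by $v_{E,n}(g)=\ord_E(g\circ f^n)$. If $Z$ is a Cartier divisor on a projective birational model of $X$, we denote by $v_{E,n}(Z)$ the value of $v_{E,n}$ on a local equation of $Z$ at the center of $v_{E,n}$. The next lemma is a form of the dimension bound for tropical varieties~\cite{Bergman}.

\begin{lemma}\label{trop}
The sequence $(v_{E,n}(Z))_n$ is piecewise recurrent of rank at most $d$. It is integer valued and grows at most exponentially.
\end{lemma}

\begin{proof}
Any $d+1$ elements of $K^*$ satisfy a non-trivial polynomial relation over the base field. For a valuation $v$ trivial on that field, two monomials of the relation have the same value. Hence the vector of the $d+1$ values lies in one of finitely many hyperplanes.

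Apply this to all $(d+1)$-element subfamilies of a finite family in $K^*$. The vector of values of the whole family then lies in one of finitely many subspaces, none of which projects onto $d+1$ of the coordinates. These subspaces have dimension at most $d$.

Now let $g_1,\dots,g_l$ be local equations of $Z$ on a finite open cover. Each term $v_{E,n+j}(Z)$, for $0\le j\le N$, is a coordinate of the vector $(v_{E,n}(g_i\circ f^j))_{i,j}$. There are finitely many ways of selecting these coordinates, which proves the first claim. Finally, $|v_{E,n}(g_i)|$ is at most the degree of the polar divisor of $g_i\circ f^n$ with respect to an ample divisor $H$. This degree is $O(\deg_{H,1}(f^n))$.
\end{proof}

\subsection{Degree sequences}

\begin{proposition}\label{deg}
Under the assumptions of Theorem~\ref{A}, there is a non-zero $P\in\Z[t]$ that sends $(\deg_{D,1}(f^n))_n$ to a piecewise recurrent integer sequence of at most exponential growth.
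\end{proposition}

\begin{proof}
For a Cartier divisor $Z$ on a projective birational model of $X$, put
\[
\delta_n(Z)=\sum_Ev_{E,n}(Z)\,(E\cdot D^{d-1}),
\]
where $E$ runs over the prime divisors of $X$. By the projection formula, this is the intersection number $((f^n)^*Z\cdot D^{d-1})$, computed on a model where the pullback is defined. In particular it vanishes if $Z$ is numerically trivial.

Let $\rho$ be the Picard number of $X$. Let $\pi\colon Y\to X$ be the normalized graph of $(f,\dots,f^\rho)$, so that $f_i=f^i\circ\pi$ is a morphism for $0\le i\le\rho$. Since $X$ is smooth, there are integers $c_i$, not all zero, such that $B=\sum c_i\pi_*f_i^*D$ is a numerically trivial Cartier divisor. The Cartier divisor $Z=\sum c_if_i^*D-\pi^*B$ is $\pi$-exceptional, and
\[
\sum_{i=0}^\rho c_i\deg_{D,1}(f^{n+i})=\delta_n(Z).
\]
Suppose that $E$ is not destabilizing, and let $x_n\in X$ be the center of $v_{E,n}$. For all $n$, the map $f$ is regular at $x_n$ and $f(x_n)=x_{n+1}$. Hence $\pi$ is an isomorphism over a neighborhood of $x_n$, and $v_{E,n}(Z)=0$. So only finitely many divisors $E$, independent of $n$, contribute to $\delta_n(Z)$. Lemma~\ref{trop} concludes the proof.
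\end{proof}

\section{Some auxiliary results on entire functions}\label{aux}

Let $\mathcal H$ be the real vector space of entire functions that are real on $\R$, with the topology of locally uniform convergence. The space $\mathcal F_1$ of lines $[w]\subset\mathcal H$ is Polish. A generator $w$ is \emph{normalized} if $\max_{|z|\le1}|w|=1$. For an entire function $w$ and $r>0$ we put
\[
w^{[r]}(z)=r^{-1}\log|w(rz)|.
\]

\subsection{Rescaling}

We use the following facts from~\cite[Theorems~3.2.12 and~3.2.13]{Hor}. Let $(u_\nu)$ be a sequence of subharmonic functions on a domain, locally uniformly bounded above. Either it tends to $-\infty$ locally uniformly, or a subsequence converges in $\Lloc$ to a subharmonic function $h$. Along such a subsequence:
\begin{itemize}
\item the Riesz measures converge vaguely;
\item $\int_Ju_\nu\,dx\to\int_Jh\,dx$ for every compact real interval $J$ in the domain;
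\item $\limsup\sup_S(u_\nu-g)\le\sup_S(h-g)$ for $S$ compact and $g$ continuous (Hartogs' lemma). In particular, $\limsup u_\nu(z_\nu)\le h(z)$ if $z_\nu\to z$.
\end{itemize}
Below, $dx$ is Lebesgue measure on the real axis, viewed as a measure on $\C$.

\begin{lemma}\label{cone}
Let $w_\nu\in\mathcal H$ be normalized, with $|w_\nu(z)|\le Ce^{C|z|}$, and let $r_\nu\to\infty$. If the Riesz measures of $w_\nu^{[r_\nu]}$ tend to $\theta\,dx$, then a subsequence of $w_\nu^{[r_\nu]}$ converges to $\chi x+\pi\theta|y|$ for some $\chi\in\R$.
\end{lemma}

\begin{proof}
The normalization excludes the limit $-\infty$, and gives $h(0)\ge0$ for a limit $h$. The harmonic function $h-\pi\theta|y|$ is at most $C|z|$, so it is affine. It vanishes at $0$ and is even in $y$.
\end{proof}

The next lemma will provide a region where a function is exponentially small but has almost no extra zeros.

\begin{lemma}\label{zone}
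Let $H\not\equiv-\infty$ be subharmonic on $\C$, with $H\le\pi\theta|y|$ and $H(0)<0$. For every $\varepsilon>0$ there is a compact interval $J\subset\R$ such that $H<0$ on $J$ and $\mu_H(J)\le(\theta+\varepsilon)|J|$.
\end{lemma}

\begin{proof}
It suffices to find $x_0\in\R$ and $t>0$ such that $H<0$ on $(x_0-t,x_0+t)$ and $H(x_0)\ge-\varepsilon t$. Indeed, Jensen's formula then gives
\[
\int_0^t\mu_H(\overline{\D}(x_0,u))\frac{du}u\le(2\theta+\varepsilon)t,
\]
so $J=[x_0-u,x_0+u]$ works for some $u\in(0,t)$.

If $H<0$ on all of $\R$, choose $x_0\in\R$ with $H(x_0)>-\infty$ and take $t$ large. Otherwise, move an endpoint of a component of the open set $\{H<0\}\cap\R$ to the origin. After a reflection, we are in the situation where $H(0)=0$ and $H<0$ on $(0,2b)$. If no choice $x_0=t\in(0,b)$ works, then $H(t)\le-\varepsilon t$ on $(0,b)$. In each half-plane, compare the non-positive subharmonic function $H-\pi\theta|y|$ with a Poisson integral. For $|z|=\rho<b$ we get
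\[
H(z)\le\pi\theta|y|-\frac{|y|}\pi\int_\rho^b\frac{\varepsilon t\,dt}{|z-t|^2}
\le\Big(\pi\theta-\frac\varepsilon{4\pi}\log\frac b\rho\Big)|y|.
\]
For small $\rho$ this has negative mean on the circle, contradicting $H(0)=0$.
\end{proof}

\subsection{Stationary limits}

Let $\sigma$ be the translation $w\mapsto w(\cdot+1)$. A random line $[W]\in\mathcal F_1$ is \emph{stationary} if its law is $\sigma$-invariant. Its \emph{intensity} is then the expected number of zeros of $W$ in the strip $0\le x<1$.

\begin{lemma}\label{limit}
Let $w_\nu\in\mathcal H$ and $r_\nu\to\infty$. Assume that $w_\nu^{[r_\nu]}\to h$ in $\Lloc$ on an open disk that is centered on $\R$ and contains a compact interval $J$. Let $p$ be a continuous probability density on $J$. Choose an integer $m\in r_\nu J$ with probability proportional to $p(m/r_\nu)$.

Then a subsequence of $[\sigma^mw_\nu]$ converges in law. Every limit is stationary, is almost surely of exponential type, and has intensity at most $\int_Jp\,d\mu_h$.
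\end{lemma}

\begin{proof}
Write $r=r_\nu$ and $w=w_\nu$. We claim that for every $\varepsilon>0$ there are $C,\eta>0$, independent of $\nu$, such that
\begin{equation}\label{doubling}
|w(t+z)|\le|w(t)|e^{C|z|}\qquad(|z|\le\eta r)
\end{equation}
for all $t\in rJ$ outside a set of measure $\varepsilon r$.

Take smaller concentric disks $B\Subset B'$ containing $J$. On $rB'$ write $w=Qe^g$, where $Q=\prod((z-\zeta)/r)$ and $\zeta$ runs over the $O(r)$ zeros of $w$ in $rB'$. Both $w^{[r]}$ and $Q^{[r]}$ are bounded in $L^1(B')$. Their difference is harmonic, so $g'$ is uniformly bounded on $rB$. It remains to treat $Q$, and by symmetry we may assume $\im z\ge0$.

Let $\tilde Q$ be obtained from $Q$ by moving each zero $\zeta$ to $\re\zeta-\irm|\im\zeta|$. Then $|Q|\le|\tilde Q|$ on the upper half-plane, with equality on $\R$. On that half-plane $|\tilde Q|$ increases with $y$, and $\tilde Q'/\tilde Q$ is the Cauchy transform of a positive measure of mass $\deg Q$ on $\R$. The non-tangential maximal function of such a transform exceeds $C$ only on a set of measure $O(\deg Q/C)$; this is the weak type $(1,1)$ inequality~\cite[Chapters~I and~III]{Garnett}. For $t$ outside this set, integration gives $|\tilde Q(t+z)|\le|Q(t)|e^{C|z|}$ in the cone $y\ge|x|$. By monotonicity in $y$, the bound holds in the whole half-plane with $2C$ in place of $C$. This proves~\eqref{doubling}.

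Hence, with probability $1-O(\varepsilon)-o(1)$, a normalized generator of $[\sigma^mw]$ is bounded by $e^{C(|z|+1)}$ on $|z|\le\eta r-1$. By Montel's theorem the laws are tight, and their limits are carried by functions of exponential type. The law of $m$ is asymptotically translation invariant, so the limits are stationary.

Let $\psi(z)=\max(0,1-|x|)\kappa(y)$, where $0\le\kappa\le1$ is continuous with compact support. The sum of $\psi$ over the zeros of a function is continuous on $\mathcal F_1$. Let $\tilde p\ge0$ be continuous and compactly supported in the disk, with $\tilde p>p$ on $J$. Since $\sum_m\psi(z-m)\le1$, the expectation of this sum at stage $\nu$ is at most $\int\tilde p\,d\mu_h+o(1)$. By Fatou's lemma it is at most $\int\tilde p\,d\mu_h$ in the limit. Now let $\kappa$ increase to $1$, let $\tilde p$ decrease to $p\mathbf 1_J$, and use stationarity.
\end{proof}

We say that a non-zero $w\in\mathcal H$ has \emph{density} $\theta$ if it has exponential type, has $O(t)$ zeros in the strip $|x|\le t$, and the Riesz measures of $w^{[r]}$ tend to $\theta\,dx$ as $r\to\infty$. An ergodic stationary line of exponential type and finite intensity $\theta$ almost surely has density $\theta$. To see this, apply Birkhoff's theorem to the numbers of zeros in the sets
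\begin{equation}\label{strips}
\{0\le x<1,\ |y|\ge T\},\qquad T=0,1,2,\dots,
\end{equation}
whose expectations tend to $0$ as $T\to\infty$.

\subsection{Flags and Wronskians}

Let $\mathcal F_e$ be the space of flags $\xi=(E_1\subset\dots\subset E_e)$ in $\mathcal H$ with $\dim E_j=j$. Given an adapted basis $X_1,\dots,X_e$, put
\[
w_0=1,\qquad w_j=\Wr(X_1,\dots,X_j),\qquad q_j=w_j/w_{j-1}.
\]
The lines $[w_j]$ depend only on $\xi$. The space $E_j$ is the kernel in $\mathcal H$ of the operator $\mathcal L_j$ given by the classical factorization
\begin{equation}\label{factor}
\mathcal L_jW=\frac{\Wr(X_1,\dots,X_j,W)}{w_j}
=\Big(\partial-\frac{q_j'}{q_j}\Big)\cdots\Big(\partial-\frac{q_1'}{q_1}\Big)W.
\end{equation}

\begin{lemma}\label{closed}
The map $\xi\mapsto([w_1],\dots,[w_e])$ is a closed embedding of $\mathcal F_e$ in $(\mathcal F_1)^e$.
\end{lemma}

\begin{proof}
It is continuous, and it is injective by~\eqref{factor}. Suppose that the images of a sequence of flags converge. Choose $x_0\in\R$ outside the zeros of the limits. Take for $X_j$ the element of $E_j$ that equals $(z-x_0)^{j-1}+O((z-x_0)^j)$. By continuous dependence for linear differential equations, these functions converge locally uniformly outside a discrete set. By the maximum principle they converge everywhere. Their limits are linearly independent, so the flags converge.
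\end{proof}

\begin{lemma}\label{unique}
Suppose that each $w_j$ has a density $\theta_j$, and put $\theta_0=0$. If $\vartheta=\max_j(\theta_j-\theta_{j-1})<1$, then no non-zero element of $E_e$ vanishes on $\Z$.
\end{lemma}

\begin{proof}
Let $W\in E_e$, and put $Y_0=W$ and $Y_j=\mathcal L_jW$. Then $Y_e=0$ and
\begin{equation}\label{integrate}
(Y_{j-1}/q_j)'=Y_j/q_j.
\end{equation}
Meromorphic functions with Nevanlinna characteristic $O(r)$ form a field. This field is stable under taking meromorphic primitives, by Chuang's inequality $T(r,g)=O(T(2r,g')+\log r)$~\cite{Chuang}. So~\eqref{integrate} shows that $W$ has exponential type.

Choose $x_0\in\R$ that is not the real part of a zero of any $w_j$. We claim that
\begin{equation}\label{vertical}
\log|w_j(x_0+\irm t)|=\pi\theta_jt+o(t)\qquad(t\to+\infty).
\end{equation}
Let $\zeta_1,\dots,\zeta_n$ be the zeros of $w_j$ in $\D(x_0+\irm t,t/2)$. By the definition of density, $n=o(t)$, and we can order them so that $|\re\zeta_l-x_0|\ge cl$ for a fixed $c>0$. The potential $U(z)=t^{-1}\sum_l\log|z-(\zeta_l-x_0)/t|$ tends to $0$ in $\Lloc$, and
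\[
0\le-U(\irm)\le t^{-1}\sum_{l\le n}\log\frac t{cl}\longrightarrow0.
\]
The function $t^{-1}\log|w_j(x_0+tz)|-U(z)$ is harmonic on $\D(\irm,1/2)$. By Lemma~\ref{cone} its value at $\irm$ tends to $\pi\theta_j$. This proves~\eqref{vertical}.

Integrate~\eqref{integrate} along the vertical line through $x_0$, for $j=e,\dots,1$ in turn. By~\eqref{vertical}, each step gives $|Y_{j-1}(x_0+\irm t)|\le e^{(\pi\vartheta+o(1))t}$. Since $W$ is real, its indicator is at most $\pi\vartheta<\pi$ in both vertical directions. Carlson's theorem~\cite[\S9.2]{Boas} states that a function of exponential type with this property is zero if it vanishes at the positive integers.
\end{proof}

\section{Proof of Theorem~\ref{C} and its consequences}\label{proof}

\subsection{Proof of Theorem~\ref{C}}

There are three steps.
\begin{itemize}
\item Step 1: We prove a stationary version of the theorem.
\item Step 2: We remove the poles of $A$ and interpolate its coefficients.
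\item Step 3: We choose a stationary limit that contradicts Step 1.
\end{itemize}

\noindent\emph{Step 1}: For a function $W$, write $W|_N=(W(-N),\dots,W(N))$.

\begin{proposition}\label{rigid}
For each $N$, let $\mathcal V_N$ be a finite set of subspaces of $\C^{2N+1}$ of dimension at most $s$. Let $[W]\in\mathcal F_1$ be an ergodic stationary random line of exponential type and intensity $\theta<1$. Assume that almost surely, for every $N$, the vector $W|_N$ lies in a member of $\mathcal V_N$. Then the integer translates of $W$ are almost surely linearly dependent.
\end{proposition}

\begin{proof}
Suppose not. By ergodicity, the translates are almost surely independent. Call an ergodic $\sigma$-invariant law on $\mathcal F_e$ \emph{admissible} if:
\begin{enumerate}
\item[(a)] $E_1$ has the law of $[W]$;
\item[(b)] each $[w_j]$ is almost surely of exponential type and has finite intensity $\theta_j<\theta_{j-1}+1$, where $\theta_0=0$;
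\item[(c)] almost surely, for every $N$, the space $E_e|_N$ is contained in a member of $\mathcal V_N$.
\end{enumerate}
The law of $[W]$ is admissible. By Lemma~\ref{unique} and (c), an admissible law has $e\le s$. Take an admissible law $\mathbf P$ with $e$ maximal. We will construct one on $\mathcal F_{e+1}$.

\medskip\noindent\emph{Two close translates.}
For $V\in\mathcal V_N$, let $d_V([W])$ be the distance from $W|_N$ to $V$, with $W$ normalized. Consider the countable family of integrable functions on $\mathcal F_e$ consisting of:
\begin{itemize}
\item the numbers of zeros of $w_1$ in the sets~\eqref{strips};
\item countably many bounded continuous functions that determine convergence in law;
\item the indicator functions of the sets $\{0<d_V(E_1)<1/l\}$, for all $N$, $V$ and $l\ge1$.
\end{itemize}
By the theorems of Birkhoff and Egorov, there is a set $\mathcal K$ of positive measure on which the forward and backward averages of each of these functions converge uniformly. In particular, averages over the integers of $rJ$ converge uniformly on $\mathcal K$ as $r\to\infty$, for each compact interval $J$. We may also assume that, on $\mathcal K$, the normalized $w_1$ satisfies a uniform bound $Ce^{C|z|}$, its translates are independent, and $w_e$ has density $\theta_e$.

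By Poincar\'e recurrence, there are $\xi\in\mathcal K$ and $n_\nu\to\infty$ such that $\sigma^{n_\nu}\xi\in\mathcal K$ and $\sigma^{n_\nu}\xi\to\xi$. We choose $\xi$ so that (c) holds along its whole orbit. From now on $E_j$, $X_j$ and $w_j$ refer to $\xi$, with $X_1$ normalized. Let $W_\nu$ be a normalized multiple of $\sigma^{n_\nu}X_1$, with its sign chosen so that $W_\nu\to X_1$. Put
\[
G_\nu=\Wr(X_1,\dots,X_e,W_\nu).
\]
Then $G_\nu\to0$ locally uniformly. Moreover $G_\nu\ne0$ for large $\nu$, since at most $e$ translates of $X_1$ lie in $E_e$. Hence there are $r_\nu\to\infty$ with
\begin{equation}\label{scale}
\max_{|z|\le r_\nu}|G_\nu(z)|=e^{-r_\nu}.
\end{equation}

\noindent\emph{The size of the new Wronskian.}
By the choice of $\mathcal K$, Lemma~\ref{cone} applies to $W_\nu$ and to $w_e$. Along a subsequence,
\begin{equation}\label{two}
W_\nu^{[r_\nu]}\to\chi_1x+\pi\theta|y|,\qquad
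w_e^{[r_\nu]}\to\chi_2x+\pi\theta_e|y|.
\end{equation}
Put $\chi=\chi_1+\chi_2$. Expand $G_\nu=\sum_{i=0}^eM_iW_\nu^{(i)}$, where the $M_i$ are fixed entire functions. By~\eqref{factor}, each $M_i/w_e$ is a polynomial in the functions $w_j'/w_j$ and their derivatives. The lemma on the logarithmic derivative for functions of finite order~\cite{Hayman} shows that the mean of $\log^+|M_i/w_e|$ on $|z|=r$ is $O(\log r)$. So the positive part of $M_i^{[r_\nu]}-w_e^{[r_\nu]}$ tends to $0$ in $\Lloc$. The submean inequality now gives, locally uniformly,
\[
M_i^{[r_\nu]}\le\chi_2x+\pi\theta_e|y|+o(1).
\]
Likewise, Hartogs' lemma and Cauchy's estimates give $(W_\nu^{(i)})^{[r_\nu]}\le\chi_1x+\pi\theta|y|+o(1)$. Together with~\eqref{scale}, this shows that along a subsequence
\[
G_\nu^{[r_\nu]}\to\chi x+H,\qquad H\le\pi(\theta_e+\theta)|y|,\qquad H(0)\le-1,
\]
where $H\not\equiv-\infty$ is subharmonic. Since $\theta<1$, Lemma~\ref{zone} gives a compact interval $J$ with $H<0$ on $J$ and $\mu_H(J)<(\theta_e+1)|J|$.

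Let $m$ be uniformly distributed on the integers of $r_\nu J$. Consider the random flag
\[
\tilde\xi_\nu=\sigma^m(E_1\subset\dots\subset E_e\subset E_e+\R W_\nu).
\]
The law of $\sigma^m\xi$ tends to $\mathbf P$. By Lemma~\ref{limit} applied to $G_\nu$, and by Lemma~\ref{closed}, a subsequence of $\tilde\xi_\nu$ converges to a stationary law $\tilde{\mathbf P}$ on $\mathcal F_{e+1}$ lying over $\mathbf P$. Its last Wronskian has exponential type and intensity less than $\theta_e+1$.

\medskip\noindent\emph{The new flag satisfies (c).}
By upper semicontinuity and Hartogs' lemma, there is $c>0$ such that $G_\nu^{[r_\nu]}\le\chi x-c$ on $J$ for large $\nu$. By~\eqref{two}, the function $(w_eW_\nu)^{[r_\nu]}-\chi x$ is bounded above by $o(1)$ on $J$, and its integral over $J$ tends to $0$. So it tends to $0$ in $L^1(J)$. Therefore
\begin{equation}\label{small}
\Big|\frac{\mathcal L_eW_\nu}{W_\nu}\Big|=\Big|\frac{G_\nu}{w_eW_\nu}\Big|\le e^{-cr_\nu/2}
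\end{equation}
on $r_\nu J$, outside a set of measure $o(r_\nu)$.

Both marginals of the pair $(\sigma^m\xi,[\sigma^mW_\nu])$ converge in law. We may thus assume that the pair converges, say to $(\xi^*,[W^*])$. The quantity $\int_0^1\min(1,|\mathcal L_eW/W|)\,dx$ is a continuous function of a flag and a line. By~\eqref{small} it vanishes almost surely in the limit. Hence $W^*$ lies almost surely in the largest space $E_e^*$ of $\xi^*$.

Fix $V\in\mathcal V_N$ and $l\ge1$. The condition that $E_e^*|_N\subset V$ and $d_V([W^*])\ge1/l$ is closed and has probability zero. By the choice of $\mathcal K$, it follows that
\[
\limsup_\nu\ \mathrm{Prob}\big((\sigma^mE_e)|_N\subset V,\ (\sigma^mW_\nu)|_N\notin V\big)
\le\mathbf P\big(0<d_V(E_1)<1/l\big).
\]
The right side tends to $0$ as $l\to\infty$, and $\mathcal V_N$ is finite. So, with probability tending to $1$, the largest space of $\tilde\xi_\nu$ restricts into a member of $\mathcal V_N$. This condition is closed, hence $\tilde{\mathbf P}$ satisfies (c).

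Since $\mathbf P$ is ergodic, almost every ergodic component of $\tilde{\mathbf P}$ lies over $\mathbf P$. For a set of components of positive measure, the last intensity is less than $\theta_e+1$. Almost all of these are admissible, which contradicts the maximality of $e$.
\end{proof}

\noindent\emph{Step 2}: Let $(a_n)$ have rank at most $s$, and let $R\in(0,\infty]$ be the radius of meromorphy of $A$.

\begin{lemma}
The function $A$ has finitely many poles in $\D(0,R)$.
\end{lemma}

\begin{proof}
Otherwise it has poles $\zeta_0,\dots,\zeta_s$ of distinct moduli. Choose polynomials $Q_i$ such that the only pole of $Q_iA$ in $|z|\le|\zeta_i|$ is a simple pole at $\zeta_i$. The $n$-th coefficient of $Q_iA$ is asymptotic to $c_i\zeta_i^{-n}$, with $c_i\ne0$. These $s+1$ coefficients are fixed linear forms in one window of $a$. Some subspace of dimension at most $s$ contains that window for infinitely many $n$. For these $n$ the coefficients satisfy a fixed non-trivial linear relation. This is impossible, as their growth rates differ.
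\end{proof}

If $R=\infty$, we are in the first case of Theorem~\ref{C}. The last assertion of the theorem follows from Borel's theorem~\cite{Borel}: a series in $\Z[[z]]$ that is meromorphic on a disk of radius greater than $1$ is rational.

Assume from now on that $R<\infty$ and that $A$ continues across an arc. We seek a contradiction. Multiplying by a polynomial and rescaling $z$, we may assume that $R=1$ and that $A$ is holomorphic on $\D(0,1)$ and near $-1$. The series $\sum(\re a_n)z^n$ and $\sum(\im a_n)z^n$ are then also holomorphic on $\D(0,1)$ and near $-1$, and one of them has radius of meromorphy $1$. After enlarging $s$, we may thus assume that the $a_n$ are real. Since $R=1$,
\begin{equation}\label{root}
\limsup_n|(Pa)_n|^{1/n}=1\qquad\text{for every non-zero polynomial }P.
\end{equation}

Choose $\tau<\pi$ and $\eta>0$ such that $A$ is holomorphic near the sector $\{|t|\le e^\eta,\ |\arg t|\ge\tau\}$. Let $\Gamma$ consist of the arc $\{|t|=e^{-\varepsilon},\ |\arg t|\le\tau\}$, the arcs $\{|t|=e^\eta,\ \tau\le|\arg t|\le\pi\}$, and the two radial segments joining them. Using the principal branch of the logarithm, put
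\[
\phi(z)=\frac1{2\pi\irm}\int_\Gamma A(t)t^{-z-1}dt.
\]
Then $\phi\in\mathcal H$ does not depend on $\varepsilon>0$, and $\phi(n)=a_n$ for $n\ge0$. For $x\ge0$ we have
\[
|\phi(z)|\le C_\varepsilon\big(e^{\varepsilon x+\tau|y|}+e^{-\eta x+\pi|y|}\big).
\]
Fix $0<\delta<1/4$ such that $\pi|y|<\eta x$ on $\overline{\D}(1,2\delta)$. For every polynomial $P$ we get
\begin{equation}\label{sector}
(P\phi)^{[r]}\le\tau|y|+o(1)\quad\text{uniformly on }\D(1,2\delta),\text{ as }r\to\infty.
\end{equation}

\noindent\emph{Step 3}: A stationary limit of $\phi$ may well satisfy a linear recurrence. We therefore pass to $P\phi$, for a polynomial $P$ that removes most such limits.

Put $a_n=0$ for $n<0$. For $m,N\ge0$, choose a subspace $V_N(m)$ of dimension at most $s$ containing $(a_{m+i})_{|i|\le N}$, in such a way that finitely many subspaces occur for each $N$. By intersecting with the preimages of the $V_{N'}(m)$, $N'<N$, we arrange that restriction sends $V_N(m)$ into $V_{N-1}(m)$. Let $\Omega$ be the compact space of all such compatible sequences $\omega=(V_N)_N$ drawn from these finite sets. Write $\omega(m)=(V_N(m))_N$ and
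\[
U_\omega=\{u\in\C^\Z: u|_N\in V_N\text{ for all }N\}.
\]
Then $\dim U_\omega\le s$. Let $T_\omega\subset U_\omega$ be the subspace of sequences killed by some non-zero polynomial.

All the subspaces $V_N$ are defined over a countable field $F\subset\C$ that is stable under conjugation. The finite-dimensional space $T_\omega$ is stable under $\mathrm{Aut}(\C/F)$. Hence its monic minimal annihilating polynomial lies in $F[t]$. Choose non-zero real polynomials $P_1\mid P_2\mid\cdots$ such that every non-zero element of $F[t]$ divides one of them. The sets
\[
\Omega_i=\{\omega:P_iT_\omega=0\}
\]
increase to $\Omega$. They are Borel, because $T_\omega=\bigcup_j(U_\omega\cap\ker P_j)$, and $U_\omega\cap\ker P_j$ is a decreasing intersection of subspaces of $\ker P_j$ that each depend on one coordinate of $\omega$.

We now choose scales that suit all the $P_i$ at once. By~\eqref{root}, there are integers $r_\nu\to\infty$ with $|(P_\nu a)_{r_\nu}|\ge e^{-r_\nu/\nu}$. Take them so large that, for $i\le\nu$, the polynomial $P_\nu/P_i$ has degree at most $r_\nu/\nu$, and the absolute values of its coefficients have sum at most $e^{r_\nu/\nu}$. Then $|(P_ia)_n|\ge e^{-2r_\nu/\nu}$ for some $n\in[r_\nu,(1+1/\nu)r_\nu]$.

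Combine this with~\eqref{sector} and Hartogs' lemma. For each $i$, every subsequence of $(P_i\phi)^{[r_\nu]}$ has a limit point $h$ on $\D(1,2\delta)$, with $h\le\tau|y|$ and $h(1)=0$. Jensen's formula gives
\[
\int\log^+\frac\delta{|z-1|}\,d\mu_h\le\frac{2\tau\delta}\pi.
\]
On $J=[1-\delta,1+\delta]$, the function $\log(\delta/|x-1|)$ has integral $2\delta$, and $\tau<\pi$. Truncate this function at a large height and normalize it. We obtain a continuous probability density $p$ on $J$ and a number $\gamma<1$ such that
\begin{equation}\label{gamma}
\int_Jp\,d\mu_h\le\gamma
\end{equation}
for all $i$ and all limit points $h$.

Choose $m\in r_\nu J$ at random as in Lemma~\ref{limit}. Along a subsequence, $\omega(m)$ converges in law to a random $\omega\in\Omega$. Only now do we fix $i$, so large that $\mathrm{Prob}(\omega\in\Omega_i)>\gamma$, and we put $P=P_i$. By Lemma~\ref{limit} and~\eqref{gamma}, a further subsequence of $(\omega(m),[\sigma^mP\phi])$ converges in law to a pair $(\omega,[W])$. Here $[W]$ is stationary, of exponential type, and of intensity at most $\gamma$.

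For $N\ge\deg P$, consider the affine space
\[
\{u\in V_N:(Pu)_j=W(j)\text{ for }|j|\le N-\deg P\}.
\]
Its non-emptiness is a closed condition on $(\omega,[W])$, and it holds before passing to the limit. So it holds almost surely. This has two consequences. First, the windows of $W$ satisfy the hypothesis of Proposition~\ref{rigid}. Second, $W|_\Z=Pu$ for some $u\in U_\omega$, since an inverse sequence of non-empty finite-dimensional affine spaces has a non-empty limit.

By Markov's inequality, the ergodic components of $[W]$ of intensity less than $1$ have total mass at least $1-\gamma$. On these components, $W|_\Z$ is almost surely non-zero. By Proposition~\ref{rigid}, it is also almost surely killed by a non-zero polynomial. With positive probability these two properties hold together with $\omega\in\Omega_i$. But then $u\in T_\omega$, so $W|_\Z=Pu=0$. This contradiction proves Theorem~\ref{C}.\qed

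\subsection{Proof of Theorem~\ref{A} and Corollary~\ref{B}}

By Proposition~\ref{deg}, a non-zero polynomial multiple of $\Delta_{1,f,D}$ differs by a polynomial from a convergent integer series with piecewise recurrent coefficients. Theorem~\ref{A} thus follows from Theorem~\ref{C}.

In case 1 of Corollary~\ref{B}, every destabilizing divisor lies in the complement of the invariant open set. So there are finitely many.

In case 2, suppose that $f$ is an isomorphism in codimension one on a smooth variety $U$. Choose a smooth projective $X'$ with birational morphisms to $X$ and to a completion of $U$. The strict transforms of the prime divisors of $U$ are permuted by $f$. They are not destabilizing, because the indeterminacy locus has codimension at least two. All but finitely many prime divisors of $X'$ are of this form. We apply Theorem~\ref{A} to $X'$ and the pullback of $D$, which has the same degree sequence.\qed

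\subsection{Proof of Corollary~\ref{D}}

Part 2 follows from Lemma~\ref{trop} and Theorem~\ref{C}.

For part 1, let $M$ be the matrix of $f$ and let $\Pi$ be the polytope of $D$. By~\cite[Proposition~4.1]{FW}, $\deg_{D,k}(f^n)$ equals $d!$ times the mixed volume of $k$ copies of $M^n\Pi$ and $d-k$ copies of $\Pi$. A fine mixed subdivision~\cite[\S2]{HS} expresses it, up to a fixed factor, as a sum of terms
\[
|\det(M^nu_1,\dots,M^nu_k,u'_1,\dots,u'_{d-k})|.
\]
The sum runs over a set of pairs of simplices spanned by vertices of $\Pi$, and the $u_i$, $u_j'$ are their edge vectors. This set and the signs of the determinants depend on $n$, but there are finitely many possibilities. Hence $\deg_{D,k}(f^n)=L_n(\Lambda^kM^n)$, where $L_n$ ranges over a finite set of linear forms. A window of given length is therefore the image of $\Lambda^kM^n$ under one of finitely many linear maps. So the sequence has rank at most $\binom dk^2$, and Theorem~\ref{C} applies.\qed

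\section{Two examples}\label{ex}

\subsection{Proof of the first part of Theorem~\ref{E}}

We encode in the degrees a particle bouncing between two walls, one of which recedes. Subtraction is simulated with a growing offset, a device also used for value iteration in~\cite{BKNPS}.

Start from $p=\ell=u=0$ and $c=1$. At each step put $\alpha=\max(0,1-p)$ and $\beta=\max(0,p-\ell)$, and update by
\[
u'=u+\alpha-\beta,\quad p'=p+2u'-1,\quad \ell'=\ell+\beta,\quad c'=11c+2\alpha+2\beta+1.
\]
By induction, $(p,\ell,u)=(0,j,0)$ at time $j(j+1)$. Then $p$ rises to $j+1$ at time $(j+1)^2$ and falls back to $0$. Hence
\[
\Theta_1=\sum_n\alpha_nz^n=\sum_{j\ge0}z^{j^2+j},\qquad
\Theta_2=\sum_n\beta_nz^n=\sum_{j\ge1}z^{j^2}.
\]

Take eight variables $T,C,P_\pm,L_\pm,U_\pm$, meant to have degrees $1$, $c$, $c\pm p$, $c\pm\ell$, $c\pm u$. The polynomials $A=C+TP_-$ and $B=C^2+P_+L_-$ then have degrees $c+\alpha$ and $2c+\beta$. Define $f$ by
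\begin{align*}
T&\mapsto T,& C&\mapsto C+TC^5A^2B^2,\\
P_+&\mapsto P_++C^4A^4P_+U_+^2,& P_-&\mapsto P_-+T^2B^4P_-U_-^2,\\
L_+&\mapsto L_++TC^2A^2B^3L_+,& L_-&\mapsto L_-+TC^6A^2BL_-,\\
U_+&\mapsto U_++TC^5A^3BU_+,& U_-&\mapsto U_-+TC^3AB^3U_-.
\end{align*}
This map is tangent to the identity at $0$, so it is dominant. Its coefficients are positive, so no cancellation occurs under iteration. The seven products have degrees $c'$, $c'\pm p'$, $c'\pm\ell'$, $c'\pm u'$, which exceed those of the linear terms. By induction, the coordinates of $f^n$ have the intended degrees. Since $0\le u_n\le p_n$, we get $\deg(f^n)=c_n+\max(p_n,\ell_n)=c_n+\ell_{n+1}$. Summing over $n$ gives
\[
(1-z)(1-11z)\Delta_{1,f}=1+2z(1-z)\Theta_1+(1-9z-2z^2)\Theta_2.
\]
The right side has infinitely many non-zero coefficients and arbitrarily long gaps, so it is not rational. The theta constants $2z^{1/4}\Theta_1$ and $1+2\Theta_2$ satisfy algebraic differential equations~\cite{Jacobi}. Differentially algebraic functions form a field, so $\Delta_{1,f}\in\mathrm{DiA}$.\qed

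\subsection{Proof of the second part of Theorem~\ref{E}}

Let $n\ge1$. We have $f^n=(x,y_n,gw)$, where
\[
y_0=y,\qquad y_{j+1}=x(y_j^2-1),\qquad g=\prod_{j=0}^{n-1}x(y_j-1)^2.
\]
The number $\deg_2(f^n)$ is the degree of the preimage of a general line $\{y=a+bx,\ w=c+ex\}$. This preimage is birational to the smooth projective model $\mathcal C$ of the plane curve $y_n=a+bx$. On $\mathcal C$ we have $w=(c+ex)/g$, and $x$ has degree $2^n$. Thus
\[
\deg_2(f^n)=\sum_{q\in\mathcal C}\max(0,-\ord_qx,-\ord_qy,-\ord_qw).
\]
We use the relations $y_j^2=1+y_{j+1}/x$ at three kinds of points.

\emph{Points over $x=0$.} Normalize the valuation by $v(x)=1$. Then $v(y_{n-j})=-1+2^{-j}$. So there is a single such point, with ramification index $2^n$. There $y$ has a pole of order $2^n-1$, and $-\ord g=(n-2)2^n+2\ge0$. Hence $w$ is regular, and the contribution is $2^n-1$.

\emph{Points over $x=\infty$.} Here $y_{n-1}$ tends to $\pm\sqrt{1+b}\notin\{0,\pm1\}$. For $j\le n-2$ we have
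\[
y_j=\epsilon_j\Big(1+\frac{y_{j+1}}{2x}+O(x^{-2})\Big),\qquad\epsilon_j=\pm1.
\]
So there are $2^n$ unramified points, two for each sign vector $\epsilon$. The factor $x(y_j-1)^2$ has order $\epsilon_j$ if $j\le n-2$, and order $-1$ if $j=n-1$. With $S(\epsilon)=\sum\epsilon_j$ we get $\ord g=S-1$ and $\ord w=-S$. Each point contributes $\max(1,S)$.

\emph{The remaining points.} The functions $x$, $y$ and $g$ are regular there. The orders of $g$ over $x=\infty$ add up to $-2^n$. Hence $g$ has $(n-1)2^n+2$ zeros among the remaining points. For general $c$ and $e$, these are exactly the poles of $w$.

Adding the contributions gives
\[
\deg_2(f^n)=n2^n+1+2\sum_{\epsilon\in\{\pm1\}^{n-1}}\max(1,S(\epsilon)).
\]
Sign vectors with sum $j\ge0$, counted by length, have generating function $\varrho^j/\sqrt{1-4z^2}$, where $\varrho=(1-\sqrt{1-4z^2})/(2z)$. Moreover $\sum_{j\ge2}(j-1)\varrho^j=z\varrho/(1-2z)$. Writing $\max(1,S)=1+\max(0,S-1)$, we obtain
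\[
2\sum_{m\ge0}z^m\sum_{\epsilon\in\{\pm1\}^m}\max(1,S(\epsilon))
=\frac1{1-2z}\Big(1+\frac1{\sqrt{1-4z^2}}\Big).
\]
The stated formula for $\Delta_{2,f}=1+5z+13z^2+35z^3+\cdots$ follows.\qed

\end{document}
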